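# The stable mod p cohomology of congruence subgroups in all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Randal-Williams proved that, for $p$ odd and $n$ large, the mod $p$ cohomology of $SL_n(\mathbb Z,p^m)$ in degrees below $p-1$ is an exterior algebra tensored with completed cohomology. He asked what happens in higher degrees, over number rings, and for symplectic groups. We prove the formula in all stable degrees for every $p^m\ge4$, and show that it fails for $p^m=3$. We also prove it for special linear and symplectic groups over any number ring, at all $p$-power levels when $p\geq 5$. The main tool is Djament and Touzé's description of functor homology over $\mathbb F_p$-linear categories.

## 1. Introduction

Put $k=\mathbb F_p$. Cohomology has coefficients in $k$ unless indicated, and is continuous for profinite groups. Tensor products and duals $(-)^\vee$ are over $k$.

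### Previous results

Let $SL_n(\mathbb Z,p^m)$ be the principal congruence subgroup of level $p^m$. Calegari and Emerton [CE] proved that the completed cohomology $\operatorname{colim}_m H^*(SL_n(\mathbb Z,p^m))$ stabilises in $n$. Calegari [Ca] expressed its stable value $\widetilde H^*$ through algebraic $K$-theory. The problem is to return to finite level, where one hopes that for large $n$

$$H^*(SL_n(\mathbb Z,p^m))\cong \Lambda^*(\mathfrak{sl}_n(k)^\vee)\otimes\widetilde H^*. \tag{$*$}$$

Degree 1 was computed by Lee and Szczarba [LS], and degree 2 by Calegari [Ca]. Calegari also treated certain "very regular" split primes of imaginary quadratic fields. The order of growth in $n$ is known in every degree; see [CMNR].

The best previous result is due to Randal-Williams [RW, Theorem A]. Confirming a proposal of Calegari, he proved $(*)$, as algebras and representations, for $p$ odd and **in degrees less than $p-1$**. He then asked [RW, Questions 1–3]:

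1. What happens beyond this range?
2. Is there a corresponding description of $H^*(SL_n(\mathcal O,\mathfrak p^m))$ for a number ring $\mathcal O$?
3. What is the analogue for groups such as $Sp_{2n}(\mathbb Z,p^m)$?

### New results

Let $\mathcal O$ be the ring of integers of a number field. Let $S$ be a nonempty set of primes above $p$, and put $\widehat{\mathcal O}=\prod_{\mathfrak p\in S}\mathcal O_{\mathfrak p}$. Let $\mathbf G_n$ be $SL_n$ or $Sp_{2n}$. In the symplectic case we always assume that $p$ is odd.

Put $\Gamma_n=\mathbf G_n(\mathcal O)$ and $G_n=\mathbf G_n(\widehat{\mathcal O})$. For an open ideal $\mathfrak a\subset\widehat{\mathcal O}$, let $G_n(\mathfrak a)$ be the kernel of reduction modulo $\mathfrak a$, and put $\Gamma_n(\mathfrak a)=\Gamma_n\cap G_n(\mathfrak a)$. Finally, set

$$\widetilde H_n^*=\operatorname{colim}_jH^*(\Gamma_n(p^j)),\qquad q=\begin{cases}p&\text{if }p\ge5,\\ p^2&\text{if }p=2,3.\end{cases}$$

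**Theorem A.** *There is an absolute constant $c$ such that the following hold in degrees $\le d$ whenever $n\ge2d+c$.*

1. *The completed cohomology $\widetilde H^*_n$ is finite-dimensional and independent of $n$, and $G_n$ acts trivially on it. Write $\widetilde H^*$ for its stable value.*
2. *For every open subgroup $L\subseteq G_n(q)$ there is an isomorphism of $H^*(L)$-modules*
$$H^*(\Gamma_n\cap L)\cong H^*(L)\otimes\widetilde H^*.$$
3. *If $p$ is odd, it can be chosen to be an isomorphism of algebras.*
4. *If $L$ is normal in $G_n$, it can be chosen to be an isomorphism of algebras and of $G_n/L$-representations in either of these cases:*
   - *(a) $L\subseteq G_n(pq)$;*
   - *(b) $p\ge5$ and all primes in $S$ are unramified.*

Part 1 is due to Calegari and Emerton for $SL_n$ when $S$ contains all primes above $p$. It formally implies the other parts at a level depending on $d$. The content of parts 2–4 is that one fixed small level works for all $d$.

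For $\mathfrak a\subseteq p\widehat{\mathcal O}$ (or $\mathfrak a\subseteq4\widehat{\mathcal O}$ if $p=2$), the group $G_n(\mathfrak a)$ is uniform, with Frattini subgroup $G_n(p\mathfrak a)$. By Lazard's theorem its cohomology is the exterior algebra on $H^1$ [La, SW]. This gives the first two parts of the following corollary. The third is deduced in §8.

**Corollary B.** *In degrees $\le d$, for $n\ge 2d+c$:*

1. *Formula $(*)$ holds additively for all $p^m\ge4$. It holds as algebras for $p^m\ge5$, and as algebras and representations if moreover $p^m\ne9$.*
2. *Let $\mathfrak p$ lie above $p\ge5$ with ramification index $\epsilon$, and take $S=\{\mathfrak p\}$. For $m\ge\epsilon$ there is an isomorphism of algebras*
$$H^*(\mathbf G_n(\mathcal O,\mathfrak p^m))\cong\Lambda^*\big((\operatorname{Lie}\mathbf G_n\otimes_{\mathbb Z}\mathfrak p^m/\mathfrak p^{m+\epsilon})^\vee\big)\otimes\widetilde H^*.$$
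*It can be chosen equivariant if $\epsilon=1$ or $m\ge2\epsilon$.*
3. *If $p$ is an odd regular prime and $p^m\ne3$, then $H^*(SL_n(\mathbb Z,p^m))$ is the algebra*
$$\Lambda^*(\mathfrak{sl}_n(k)^\vee)\otimes k[x_2,x_6,x_{10},\dots]\otimes\bigotimes_{i\ge1}\Lambda[y_{2i(p-1)-1}]\otimes k[z_{2i(p-1)}].$$

Some restrictions are necessary. In §8 we show that $(*)$ fails at level 3, and that equivariance can fail at level $p$ when $p$ ramifies. We do not give a general description at levels not divisible by $q$, or for symplectic groups at $p=2$. Over $\mathbb Z$ we leave open equivariance at levels 4 and 9, and multiplicativity at level 4.

### Method

Djament and Touzé [DT] show that, over any $\mathbb F_p$-linear additive category, Ext between additive functors is the additive Ext tensored with an algebra of universal classes $e_1,e_2,\dots$. These classes are pulled back from $\mathbb F_p$-vector spaces.

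We apply this freeness to projective $\widehat{\mathcal O}/p$-modules. There $e_1$ appears as the class of the extension $\mathbf G_n(\widehat{\mathcal O}/p^2)\to\mathbf G_n(\widehat{\mathcal O}/p)$, so it governs a Hochschild–Serre differential $d_2$. Freeness makes $d_2$ injective on invariants. An obstruction to Theorem A(2) would give a nonzero invariant contradicting this injectivity.

The use of completed cohomology, and of twisted cohomology of the finite quotient, follows [Ca, RW]. The difficulty in degrees $t\ge p$ is that $\Lambda^t$ is no longer a summand of a tensor power. We get around it with a chain-level norm map (§4), and by extending scalars from the exterior algebra to a shuffle algebra (§5).

## 2. Stability of completed cohomology

The group $G_n$ is generated by its root subgroups, so $\Gamma_n$ is dense in it. Hence $G_n$ acts smoothly on $\widetilde H_n^*$. Let $\rho_n:\widetilde H^*_n\to\widetilde H^*_{n-1}$ be restriction. The next lemma builds on the observation of [CE] that unipotent radicals are invisible to completed cohomology.

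**Lemma 2.1.** *For $n\ge3$ and $g\in G_n$ we have $\rho_n\circ g=\rho_n$.*

*Proof.* Consider the two opposite parabolic subgroups whose common Levi subgroup has derived group $\mathbf G_{n-1}$. Let $\mathbf Y$ be the unipotent radical of either. It is a vector group or a Heisenberg group. For an ideal $\mathfrak b\subset\mathcal O$, write $\mathbf Y(\mathfrak b)$ for the kernel of reduction on $\mathbf Y(\mathcal O)$.

Write $p\mathcal O=IJ$, with $I$ supported on $S$ and $J$ away from $S$. Put
$$P_j=\Gamma_{n-1}(p^j)\ltimes\mathbf Y(I^j),\qquad Y_j=\mathbf Y(p^j\mathcal O).$$
For a lattice $M$, the inclusion $pM\subset M$ is zero on $H^{>0}$. Apply this to $Y_j$, or to its centre and central quotient. We get $\operatorname{colim}_jH^{>0}(Y_j)=0$, and therefore
$$\operatorname{colim}_jH^*(P_j/Y_j)\cong\operatorname{colim}_jH^*(P_j).$$

By the Chinese remainder theorem, $\mathbf Y(\mathcal O)=\mathbf Y(I^j)\mathbf Y(J^j)$. The first factor lies in $P_j$. For the second we have $[P_j,\mathbf Y(J^j)]\subseteq P_j\cap\mathbf Y(J^j)=Y_j$. So $\mathbf Y(\mathcal O)$ acts on $P_j/Y_j$ by inner automorphisms, and hence trivially on $\operatorname{colim}H^*(P_j)$.

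Since $\rho_n$ factors through this colimit, the lemma holds for $g\in\mathbf Y(\mathcal O)$. The elements for which it holds form a closed subgroup. By the commutator relations, the two groups $\mathbf Y(\widehat{\mathcal O})$ generate all root subgroups, and hence $G_n$. ∎

**Proposition 2.2.** *There is an absolute constant $c$ such that $\rho_n$ is injective in degree $d$ for $n\ge2d+c$, and bijective for $n>2d+c$.*

*Proof.* We use Quillen's method. Let $A$ be $\mathcal O$ or a finite quotient of it. In the linear case, let $\Omega_r(A)$ be the set of $r$-tuples of pairs $(v_i,\phi_i)\in A^n\times (A^n)^*$ with $\phi_i(v_j)=\delta_{ij}$. In the symplectic case, use $r$-tuples of mutually orthogonal hyperbolic pairs. For $r<n$ we have $\Omega_r(A)=\mathbf G_n(A)/\mathbf G_{n-r}(A)$.

The augmented complex $\operatorname{Map}(\Omega_\bullet(A),k)$ is exact at position $r$ if $n\ge2r+c_0$ [Ch; MvdK; RWW, §5]. The constant $c_0\geq3$ can be taken absolute, since these rings have dimension at most one. Put $c=c_0+4$ and induct on $d$. Let $n\geq 2d+c$.

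Take the $\Gamma_n(p^j)$-hypercohomology of this complex for $A=\mathcal O$, and pass to the colimit over $j$. Shapiro's lemma gives a spectral sequence
$$E_1^{r,b}=\operatorname{Ind}_{G_{n-r}}^{G_n}\widetilde H^b_{n-r}\qquad(r<n),$$
where induction is smooth. It converges to zero in total degrees $\le d+2$. The row $b=0$ is the colimit of the complexes for $A=\widehat{\mathcal O}/p^j$, so it is exact for $r\le d+2$.

Cup product is a map of complexes $\widetilde H^b_n\otimes E_1^{\bullet,0}\to E_1^{\bullet,b}$. In position $r$ it is induced from the restriction $\widetilde H^b_n\to\widetilde H^b_{n-r}$. Suppose $b<d$ and $n-r\ge2b+c$. By induction this map is bijective in position $r$ and injective in position $r+1$. So $E_2^{r,b}=0$, provided $r\le d+2$.

This covers all targets of higher differentials leaving $E_2^{0,d}$, so $E_2^{0,d}=0$. Thus $x\mapsto(g\mapsto\rho_n(gx))$ is injective. By Lemma 2.1, $\rho_n$ is injective and $G_n$ acts trivially on $\widetilde H^d_n$.

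If $n>2d+c$, the same reasoning gives $E_2^{1,d}=0$. A class $y\in\widetilde H^d_{n-1}$ is $G_{n-1}$-invariant, so it defines a constant function in $E_1^{1,d}$. The two coface maps agree on this function, because an element centralising $\Gamma_{n-2}$ carries the last standard pair to the previous one. Hence $y$ is in the image of $\rho_n$. ∎

The groups $H^a(G_n)$ and $H^a(\Gamma_n)$ are finite. The spectral sequence $H^a(G_n;\widetilde H^b_n)\Rightarrow H^{a+b}(\Gamma_n)$ then shows inductively that each $\widetilde H^d$ is finite. This proves Theorem A(1).

**A reformulation.** Write $\Gamma=\Gamma_n$ and $G=G_n$. The functor $M\mapsto\bigcup_jM^{\Gamma(p^j)}$ is right adjoint to restriction from smooth $k[G]$-modules to $k[\Gamma]$-modules. Let $C$ be its derived functor applied to $k$. Then
$$H^*(C)=\widetilde H_n^*,\qquad H^*(L;C)=H^*(\Gamma\cap L)\quad\text{for open }L\subseteq G.$$

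A linear section of $H^{\le d}(\Gamma\cap L)\to\widetilde H^{\le d}$ gives an isomorphism $\bigoplus_{i\le d}\widetilde H^i[-i]\to\tau_{\le d}C$ in the derived category of smooth $L$-modules. So it gives the isomorphism of Theorem A(2). That isomorphism is multiplicative or equivariant if the section is.

Sections restrict to smaller $L$, and to smaller $n\ge2d+c$. **It therefore suffices to construct sections at level $q$, or at level $pq$ for 4(a), for arbitrarily large $n$.** From now on $n$ is prime to $p$ and large compared with all degrees and tensor powers under discussion.

## 3. Input from functor homology

Let $A=\widehat{\mathcal O}/p^m$ with $m\ge1$. Put $R=\widehat{\mathcal O}/p$ and $Q=\mathbf G_n(A)$.

In the linear case put $V=R^n$ and $V'=\operatorname{Hom}_R(V,R)$. In the symplectic case put $V=V'=R^{2n}$. In both cases there is an invariant pairing $\langle\,,\rangle:V'\times V\to R$. Put
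$$W=(V'\otimes V)^\vee,\qquad\mathfrak g=\operatorname{Lie}\mathbf G_n(R),\qquad U=\mathfrak g^\vee.$$
The module $\mathfrak g$ is an $R[Q]$-direct summand of $\operatorname{End}_R(V)$. The surjections $V'\otimes V\to\operatorname{End}_R(V)\to\mathfrak g$ give an embedding $U\subseteq W$.

Elements of $W^{\otimes s}$ are $k$-multilinear forms in $2s$ arguments $z_a$. A *matching* is a partition of these arguments into pairs. In the linear case each pair must have one argument from $V'$ and one from $V$. In the symplectic case we fix an order on each pair.

**Proposition 3.1.** *In a range of degrees tending to infinity with $n$, there is an isomorphism of graded vector spaces*
$$H_*(Q;(V'\otimes V)^{\otimes s})\cong H_*(Q)\otimes\bigoplus_{\text{matchings}}\Theta_*^{\otimes s}.$$
*Here $\Theta_0=R$ and $\Theta_1=0$. If $A=R$, then $\Theta_i=R$ for all even $i\geq0$, and $\Theta_i=0$ for odd $i$.*

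*Proof.* Let $\mathcal A$ be the category of finitely generated projective $A$-modules. Put $\pi(P)=P/pP$ and $\pi'(P)=\pi(P^*)$, and define
$$\Theta_*=\operatorname{Tor}_*^{k[\mathcal A]}(\pi',\pi).$$
The functor $\pi$ is projective among additive functors to $k$-vector spaces. So the additive Tor is $R$, concentrated in degree 0. Additive functors are closed under extensions, so additive and ordinary Ext agree in degrees 0 and 1. By duality the same holds for Tor.

If $A=R$, then $\mathcal A$ is $\mathbb F_p$-linear. In that case [DT, Corollary 2] says that $\Theta_*$ is the additive Tor tensored with a graded space having one copy of $k$ in each nonnegative even degree. This proves the assertions about $\Theta_*$.

The homology groups in the proposition stabilise [vdK, RWW]. For polynomial functors $F$ (covariant) and $F'$ (contravariant), Djament's theorem [Dj] gives
$$H_*(GL_\infty(A);F'_\infty\otimes F_\infty)\cong H_*(GL_\infty(A))\otimes\operatorname{Tor}^{k[\mathcal A]}_*(F',F),$$
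$$H_*(Sp_\infty(A);F_\infty)\cong H_*(Sp_\infty(A))\otimes\operatorname{Tor}^{k[\mathcal A]}_*(k[\mathrm{Alt}],F).$$
In the second formula 2 is invertible in $A$, and $\mathrm{Alt}(P)$ is the set of alternating forms on $P$.

*Linear case.* By [DT, §8], $\operatorname{Tor}_*(\pi'^{\otimes s},\pi^{\otimes s})$ is a sum of $s!$ copies of $\Theta_*^{\otimes s}$. To pass to $SL$, note that block sum $SL_n(A)\times A^\times\to GL_{n+1}(A)$ is a map of extensions of $A^\times$. Stability for $SL$ shows that it is a homology isomorphism in a stable range, with constant or with our twisted coefficients. Now cancel the Poincaré series of $H_*(A^\times)$.

*Symplectic case.* The sum–diagonal adjunction identifies $\operatorname{Tor}_*(k[\mathrm{Alt}],\pi^{\otimes2s})$ with Tor over $\mathcal A^{2s}$ between $\pi^{\boxtimes2s}$ and
$$\bigotimes_ak[\mathrm{Alt}(P_a)]\otimes\bigotimes_{a<b}k[\operatorname{Hom}(P_a,P_b^*)].$$
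Split each factor into $k$ and its augmentation ideal. The resulting summands are indexed by graphs, with loops allowed, on $2s$ vertices.

A constant functor has zero Tor against $\pi$. By Pirashvili's vanishing lemma, so does a tensor product of two functors vanishing at 0. Applying this in each variable leaves only the graphs whose components are single loops or single edges.

A loop contributes zero, because the automorphism $-1$ acts trivially on $k[\mathrm{Alt}]$ and by $-1$ on $\pi$. An edge contributes $\Theta_*$, by the Yoneda lemma in one variable. The Künneth formula finishes the proof. ∎

Since $Q$ is perfect, we obtain
$$H^1(Q;W^{\otimes s})=0. \tag{3.1}$$
Moreover, every $Q$-invariant in $W^{\otimes s}$ is uniquely a sum over matchings $\mathfrak m$ of the form
$$\sum_{\mathfrak m}\mu_{\mathfrak m}\Big(\bigotimes_{(a,b)\in\mathfrak m}\langle z_a,z_b\rangle\Big),\qquad\mu_{\mathfrak m}\in(R^{\otimes s})^\vee. \tag{3.2}$$
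Indeed, one recovers $\mu_{\mathfrak m}$ by placing the different pairs of $\mathfrak m$ in different coordinates. Proposition 3.1 then shows that these forms span.

**Lemma 3.2.** *Every invariant multilinear form in arguments $X_1,\dots,X_t\in\mathfrak g$ and $z_1,\dots,z_{2s}$ is a sum of forms $\mu(w_1\otimes\dots\otimes w_r)$ with $\mu\in(R^{\otimes r})^\vee$. Here each argument occurs exactly once, and each $w_i$ has the form*
$$\langle z_a,X_{i_1}\cdots X_{i_\ell}z_b\rangle\quad(\ell\ge0)\qquad\text{or}\qquad\operatorname{tr}_R(X_{i_1}\cdots X_{i_\ell})\quad(\ell\ge2).$$

*Proof.* Pull back each $X_i$ to a pair of arguments $(\phi_i,v_i)\in V'\times V$, and expand by (3.2). The pulled-back form is $R$-balanced in each such pair. By uniqueness, so is each term of the expansion.

Join the pairs of $\mathfrak m$ along the pairs $(\phi_i,v_i)$ to form paths and cycles. Being balanced means that $\mu_{\mathfrak m}$ factors through multiplication of the pairings along each path or cycle. These products are the displayed expressions, except that traces of length one may occur, and in the symplectic case signs and adjoints $X_i^*$ may occur. Now restrict from $\operatorname{End}_R(V)$ to $\mathfrak g$, where $\operatorname{tr}X=0$ and, in the symplectic case, $X^*=-X$. ∎

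For the rest of this section suppose that $A=R$ and $p\ge5$. Let $e\in H^2(Q;\mathfrak g)$ be the class of the extension $\mathbf G_n(\widehat{\mathcal O}/p^2)\to Q$. Using cup products, we may substitute $e$ for any $\mathfrak g$-argument of an invariant form. This gives classes
$$\mu\Big(\bigotimes_{(a,b)\in\mathfrak m}\langle z_a,e^{j_{ab}}z_b\rangle\Big)\in H^{2j}(Q;W^{\otimes s}),\qquad j=\sum j_{ab}. \tag{3.3}$$

**Lemma 3.3 (freeness).** *For $j\le2$, the resulting map*
$$\bigoplus_{\mathfrak m,(j_{ab})}(R^{\otimes s})^\vee\longrightarrow H^{2j}(Q;W^{\otimes s})$$
*is injective. It is bijective if $R$ is reduced.*

*Proof.* For $SL_r(k)$ with $r$ large, the extension class gives a class $e_{(r)}\in\operatorname{Ext}^2_{SL_r(k)}(k^r,k^r)$. It is a nonzero multiple of the universal class $e_1$, and $e_{(r)}^j\ne0$ for $j<p$. See [RW, §§1.3 and 2.2], based on [FLS].

Fix a matching $\mathfrak m$. Restrict to a block-diagonal subgroup $SL_r(k)^s\subset SL_n(k)\subset Q$, using the Levi embedding in the symplectic case. This inclusion lifts modulo $p^2$, so $e$ restricts to the sum of the classes of the blocks.

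Next restrict the two arguments of the $i$th pair of $\mathfrak m$ to the $i$th block $R^r$ and its dual. All classes (3.3) belonging to other matchings vanish. Up to sign, those belonging to $\mathfrak m$ become
$$(\mu\circ\text{multiplication})\otimes e_{(r)}^{j_1}\otimes\dots\otimes e_{(r)}^{j_s}.$$
Injectivity follows from the Künneth formula.

If $R$ is reduced, it is a product of finite fields of characteristic $p$. Then $H_{>0}(Q)$ vanishes stably [Qu, FP], and Proposition 3.1 shows that the two sides have equal dimension. ∎

**Corollary 3.4.** *If $f:\mathfrak g\to W^{\otimes s}$ is $Q$-equivariant and $f_*e=0$, then $f=0$.*

*Proof.* By Lemma 3.2, $f(X)$ is a sum of expressions (3.3) with $j=1$ and with $X$ in place of $e$. Apply Lemma 3.3. ∎

## 4. The differential $d_2$

Put $N=G(q)$, $Q=G/N$ and $\Lambda=H^*(N)=\Lambda^*U$. We study the Hochschild–Serre spectral sequence
$$E_2^{a,t}=H^a(Q;\Lambda^t)\Longrightarrow H^{a+t}(G). \tag{4.1}$$
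Give $T=\bigoplus_sW^{\otimes s}$ the signed shuffle product. Antisymmetrisation
$$\alpha(u_1\wedge\dots\wedge u_t)=\sum_{\sigma\in\Sigma_t}\operatorname{sgn}(\sigma)\,u_{\sigma1}\otimes\dots\otimes u_{\sigma t}$$
is an injective, $Q$-equivariant algebra map $\Lambda\to T$ in every characteristic.

Let $\mathcal C$ be the normalised cochain complex of the cosimplicial commutative algebra $\operatorname{Map}_{\rm cts}(G^{\bullet+1},k)^N$. It is a complex of $Q$-modules whose hypercohomology spectral sequence is (4.1). Put $\mathcal E=\tau_{\le1}\mathcal C$ and $[t]=\{1,\dots,t\}$. The group $\Sigma_t$ acts on $\mathcal E^{\otimes t}$ with Koszul signs, and
$$H^{t-j}(\mathcal E^{\otimes t})=\bigoplus_{J\subseteq[t],\ |J|=j}U^{\otimes([t]\setminus J)}. \tag{4.2}$$

Suppose $p\ge5$. The class of $\mathcal E$ in $\operatorname{Ext}_Q^2(U,k)=H^2(Q;\mathfrak g)$ is $\pm e$, by the usual description of transgression. Consequently, in the $Q$-hypercohomology spectral sequence of $\mathcal E^{\otimes t}$, the component of $d_2$ from $J$ to $J\cup\{i\}$ substitutes $\pm e$ for the $i$th argument. All other components vanish. This follows by naturality, using $k\to\mathcal E$ in the positions of $J$, and $\mathcal E\to U[-1]$ in the positions outside $J\cup\{i\}$.

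We also use the fact that, for $p\ge5$ and all $r$,
$$H_a(\Sigma_r;k)=H_a(\Sigma_r;\operatorname{sgn})=0\qquad(a=1,2). \tag{4.3}$$
These groups are summands of the homology of the alternating group. Its abelianisation and its Schur multiplier both have order dividing 6.

**Lemma 4.1.** *Let $p\ge5$ and $t\ge2$. In the derived category of $k[Q\times\Sigma_t]$-modules there is a map*
$$\nu:\tau_{\le t}\mathcal C\longrightarrow\tau_{\ge t-2}(\mathcal E^{\otimes t}),$$
*where $\Sigma_t$ acts trivially on the source. On $H^{t-j}$, for $j=0,1,2$, each of its components in (4.2) is $j!\,\alpha$.*

*Proof.* Cochains of a cosimplicial commutative algebra form an $E_\infty$-algebra, naturally in that algebra [HS]. So there are a free resolution $\mathcal W$ of $k$ over $\Sigma_t$ and a $Q$-equivariant chain map
$$\mathcal X:=\mathcal W\otimes_{k[\Sigma_t]}\mathcal E^{\otimes t}\longrightarrow\tau_{\le t}\mathcal C$$
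inducing the cup product.

Consider the spectral sequence $H_a(\Sigma_t;H^b(\mathcal E^{\otimes t}))\Rightarrow H^{b-a}(\mathcal X)$. Its coefficient modules vanish for $b>t$. They are sums of modules induced from products of trivial and sign characters of Young subgroups. By (4.3), the columns $a=1,2$ vanish.

Hence for $t-2\le b\le t$, the first map in
$$\Lambda^bU=H^b(\mathcal E^{\otimes t})_{\Sigma_t}\longrightarrow H^b(\mathcal X)\longrightarrow H^b(\mathcal C)=\Lambda^bU$$
is surjective. The composite is the identity, so both maps are isomorphisms. Therefore $\tau_{\ge t-2}\mathcal X\simeq\tau_{\ge t-2}\tau_{\le t}\mathcal C$.

Define $\nu$ using this equivalence and the truncation of
$$\mathcal X\longrightarrow(\mathcal E^{\otimes t})_{\Sigma_t}\xrightarrow{\ \sum_\sigma\sigma\ }\mathcal E^{\otimes t}.$$
The norm of $u_1\otimes\dots\otimes u_{t-j}\otimes1^{\otimes j}$ has the stated components. ∎

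**Proposition 4.2.** *For every $p$ and every $t\ge2$, the following map is injective:*
$$\alpha_*d_2:(\Lambda^t)^Q\longrightarrow H^2(Q;T^{t-1}).$$

*Proof.* Suppose $p\ge5$. For an invariant $\omega$, regard $\alpha(\omega)$ as an equivariant map $f:\mathfrak g\to W^{\otimes(t-1)}$. By Lemma 4.1, $\alpha_*d_2\omega=\pm f_*e$. Apply Corollary 3.4.

Suppose $p\le3$, so that $N=G(p^2)$. Restrict to the subgroup $Q'=G(p)/N$ of $Q$, which acts trivially on $\Lambda$ and $T$. We have
$$[1+pX,1+pX']\equiv1+p^2[X,X']\pmod{p^3},\qquad[\mathfrak g,\mathfrak g]=\mathfrak g.$$
So no nonzero homomorphism $N\to k$ extends to $G(p)$. Equivalently, $d_2:U\to H^2(Q')$ is injective.

For a basis $(u_i)$ of $U$, the Leibniz rule gives
$$d_2\omega|_{Q'}=\sum_id_2(u_i)\otimes\frac{\partial\omega}{\partial u_i}\in H^2(Q')\otimes\Lambda^{t-1}.$$
This is nonzero if $\omega\ne0$, and it remains nonzero under $1\otimes\alpha$. ∎

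## 5. Degeneration

**Proposition 5.1.** *The map $H^j(\Gamma(q))\to\widetilde H^j$ is surjective.*

*Proof.* Induct on $j$, and put $D=\tau_{<j}C$. By induction, $D$ is isomorphic over $N$ to $\bigoplus_{i<j}\widetilde H^i[-i]$. Hence the $N$-cohomology of every truncation of $D$ is a free $\Lambda$-module, and truncation triangles give short exact sequences in $N$-cohomology.

Let $x\in\widetilde H^j$. Since $x$ is $G$-invariant, the triangle $D\to\tau_{\le j}C\to\widetilde H^j[-j]$ gives a class $z\in H^{j+1}(G;D)$. The class $x$ lifts to $H^j(N;C)$ exactly when $z|_N=0$.

Suppose $z|_N\ne0$. Choose the largest $i$ for which $z|_N$ has nonzero image $\omega$ in
$$B:=H^*(N;\tau_{\ge i}D).$$
By maximality, $\omega$ lies in the submodule $\Lambda\otimes\widetilde H^i$. So
$$\omega\in(\Lambda^t)^Q\otimes\widetilde H^i,\qquad t=j+1-i\ge2.$$
As $\omega$ comes from $G$, it is a permanent cycle in the Hochschild–Serre spectral sequence for $\tau_{\ge i}D$. By naturality, the class $d_2\omega$ computed in (4.1) satisfies
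$$d_2\omega\in\ker\big(H^2(Q;\Lambda^{t-1}\otimes\widetilde H^i)\to H^2(Q;B)\big). \tag{5.1}$$

Now put $B'=T\otimes_\Lambda B$. This is a free graded $T$-module with a compatible $Q$-action. Its filtration by the submodules $T^{\ge s}B'$ has quotients $T^s\otimes H^*(\tau_{\ge i}D)$, and $Q$ acts trivially on the second factor.

By (3.1), $H^1(Q;T^{>0}B')$ vanishes in degrees below $j$. So the free generators of $B'$ can be chosen $Q$-invariant, which gives an equivariant isomorphism
$$B'\cong T\otimes H^*(\tau_{\ge i}D).$$
Projecting to the generators of lowest degree gives a $Q$-map $B\to B'\to T\otimes\widetilde H^i$. Its restriction to $\Lambda\otimes\widetilde H^i$ is $\alpha\otimes1$.

Thus (5.1) implies $\alpha_*d_2\omega=0$. Proposition 4.2 gives $\omega=0$, a contradiction. ∎

This proves Theorem A(2). In particular, the kernel of $H^*(\Gamma(q))\to\widetilde H^*$ is the ideal generated by $\Lambda^1$. Classes in $\Lambda^1$ vanish on the Frattini subgroup $G(pq)$ of $N$. So restriction factors as
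$$H^*(\Gamma(q))\twoheadrightarrow\widetilde H^*\longrightarrow H^*(\Gamma(pq)).$$
The second map is a canonical, multiplicative, equivariant section. This proves Theorem A(4a).

## 6. Products

In this section $p$ is odd. Write $\mathfrak g_n$ for $\mathfrak g$ when the rank matters.

**Lemma 6.1.** *Let $\omega$ be an invariant alternating form of even degree $t>0$ on $\mathfrak g_{2n}$. Suppose it vanishes on every tuple of elements of the two diagonal blocks $\mathfrak g_n$ in which both blocks occur. Then $\omega=0$.*

*Proof.* Expand $\omega$ in traces by Lemma 3.2. For a fixed-point-free permutation $\gamma\in\Sigma_t$ and $r_i\in R$, evaluate at
$$X_i=r_iE_{i,\gamma(i)}.$$
In the symplectic case these matrices are embedded through the Levi subalgebra.

A term contributes only if its words are the cycles of $\gamma$, up to rotation and, in the symplectic case, reversal. Each trace is then a nonzero constant times the product of the corresponding $r_i$. So these values determine $\omega$, and they depend only on the products of the $r_i$ along the cycles.

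If $\gamma$ has at least two cycles, conjugate one cycle into the first block and the others into the second. The value is zero by hypothesis.

If $\gamma$ is a $t$-cycle, conjugate by its permutation matrix, correcting the determinant in an unused coordinate. This permutes the matrices $E_{i,\gamma(i)}$ by the odd permutation $\gamma$. So the value equals its own negative. ∎

Put $\mathcal H_n=H^*(\Gamma_n(q))$, filtered by $F^t=\Lambda^{\ge t}\mathcal H_n$. By §5, in the stable range there is a canonical identification $F^t/F^{t+1}=\Lambda^t\otimes\widetilde H^*$.

Block sum defines a multiplicative coproduct $\Delta$ on $\widetilde H^*$. It is counital, since the two block inclusions are conjugate and conjugation acts trivially. By Borel's structure theorem [MM, Theorem 7.11], $\widetilde H^*$ is a tensor product of algebras of the forms $\Lambda[y]$, $k[y]$ and $k[y]/(y^{p^r})$. The first kind has $y$ of odd degree, and the other two have $y$ of even degree.

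**Proposition 6.2.** *If a homogeneous class $y\in\widetilde H^*$ satisfies $y^p=0$, then every homogeneous lift $\tilde y\in\mathcal H_n$ satisfies $\tilde y^p=0$.*

*Proof.* An element of $F^1$ of even degree is a sum of commuting elements of square zero. So $\varphi_n(y)=\tilde y^p$ is independent of the lift. The map $\varphi_n$ is linear, vanishes in odd degrees, takes $Q$-invariant values, and commutes with restriction in $n$.

Induct on the degree $i$ of $y$, which we may assume is even and positive. Write $\Delta y=y\otimes1+1\otimes y+\bar\Delta y$. Let $K$ be the kernel of the $p$th power map on $\widetilde H^{>0}$. Since $(\Delta y)^p=0$, we have
$$\bar\Delta y\in K\otimes\widetilde H^{>0}+\widetilde H^{>0}\otimes K.$$
By induction, $\varphi_n\otimes\varphi_n$ kills $\bar\Delta y$. Hence, under block sum,
$$\varphi_{2n}(y)\longmapsto\varphi_n(y)\otimes1+1\otimes\varphi_n(y). \tag{6.1}$$

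Suppose $\varphi_n(y)\ne0$. Its filtration is at least 1, because $y^p=0$. The filtration is non-increasing in $n$, so it has a constant value $t\ge1$ for large $n$. Let
$$0\ne\omega_n\in(\Lambda^t)^Q\otimes\widetilde H^{pi-t}$$
be the leading term. By (6.1), $\omega_{2n}$ maps to $\omega_n\otimes1+1\otimes\omega_n$.

By counitality, the image of $\omega_{2n}$ has component $\omega_n$ in
$$(\Lambda^t\otimes\widetilde H^0)\otimes(\Lambda^0\otimes\widetilde H^{pi-t}).$$
If $t<pi$, then $\omega_n\otimes1+1\otimes\omega_n$ has no such component. So $t=pi$, which is even. Lemma 6.1 now gives $\omega_{2n}=0$, a contradiction. ∎

Arbitrary homogeneous lifts of the generators of $\widetilde H^*$ therefore satisfy its defining relations. They define a multiplicative section, which proves Theorem A(3). If the lifts are invariant, the section is equivariant.

## 7. Equivariance at level $p$

Assume that $p\ge5$ and that the primes of $S$ are unramified. To prove Theorem A(4b), it remains to find invariant lifts. Here $R$ is a product of fields, so $U$ is a direct summand of $W$. Hence $H^1(Q;U^{\otimes t})=0$.

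### Cyclic words

In Lemma 7.1 and the proof of Proposition 7.2, we extend coefficients to a finite field $k'$ splitting $R$. Call the ring homomorphisms $\iota:R\to k'$ *colours*. They form a basis of $\operatorname{Hom}_k(R,k')$.

For a finite set $I$, let $\mathcal M(I,j)$ be the space spanned by formal commutative monomials $\prod_w\iota_w\operatorname{tr}(w)$. Here the $w$ are cyclic words of length at least 2 in the letters $e$ and $X_a$, for $a\in I$. In each monomial, every $X_a$ occurs once and $e$ occurs $j$ times. We impose two relations:

- a monomial is zero if one of its words consists only of letters $e$;
- in the symplectic case, reversing a word of length $\ell$ multiplies the monomial by $(-1)^\ell$.

**Lemma 7.1.** *For $j\le2$, evaluation is an isomorphism $\mathcal M(I,j)\cong H^{2j}(Q;U^{\otimes I})$.*

*Proof.* The relations hold in cohomology because $H^{>0}(Q)$ vanishes stably, and because $X^*=-X$ on the symplectic Lie algebra.

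By Lemma 3.3, a basis of $H^{2j}(Q;W^{\otimes I})$ is given by matchings with a colour and a power of $e$ on each pair. After extending scalars, $V=\bigoplus_\iota V^\iota$, and $\operatorname{End}_R(V)$ is the summand $\bigoplus_\iota V'^\iota\otimes V^\iota$ of $V'\otimes V$.

Restriction to this summand keeps exactly the basis elements whose colours are constant along each cycle. These are products of traces of words, each containing some $X_a$. Words of length one are allowed. In the symplectic case adjoints $X_a^*$ are allowed too, and a word is identified with its adjoint.

Finally restrict to the summand $\mathfrak g$. In the linear case this is the quotient by monomials containing some $\iota\operatorname{tr}(X_a)$. In the symplectic case it is the quotient by the relations $X_a^*=-X_a$. The result is $\mathcal M(I,j)$. ∎

Let $\mathcal D\subseteq\mathcal M(I,2)$ be the span of the monomials whose two letters $e$ lie in different words. Call a class in $H^4(Q;\Lambda)$ *decomposable* if it is a sum of products of two classes in $H^2(Q;\Lambda)$. Since $\alpha$ is multiplicative, it sends decomposable classes into $\mathcal D$.

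**Proposition 7.2.** *Let $\eta\in H^1(Q;\Lambda^t)$. Suppose that in (4.1) we have $d_2\eta=0$, and that $d_3\eta$ has a decomposable representative $w\in H^4(Q;\Lambda^{t-2})$. Then $\eta=0$.*

*Proof.* If $t<p$, then $\Lambda^t$ is a summand of $U^{\otimes t}$, so $\eta=0$. Assume $t\ge p$. Put
$$\Sigma=\Sigma_t,\qquad\mathcal Y=\tau_{\ge t-2}(\mathcal E^{\otimes t}),\qquad Y_j=H^{t-j}(\mathcal Y),\qquad M_j=H^{2j}(Q;Y_j).$$
The differential $d_2$ for $\mathcal Y$ gives a complex of $\Sigma$-modules
$$M_0\xrightarrow{\delta}M_1\xrightarrow{\delta}M_2.$$

The map $\nu$ of Lemma 4.1 identifies $\Lambda^t$ with $Y_0^\Sigma$. Inflation is injective on $H^1$, and $H^1(Q;Y_0)=0$. So $\nu$ gives an injection
$$H^1(Q;\Lambda^t)\hookrightarrow H^1(Q\times\Sigma;Y_0)=H^1(\Sigma;M_0).$$
It suffices to show that the image $\nu\eta$ vanishes.

*Step 1. There are a cocycle $\xi:\Sigma\to M_0$ representing $\nu\eta$ and an element $b\in M_1$ such that*
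$$\delta\xi(\sigma)=\sigma b-b,\qquad\delta b=\pm\nu w. \tag{7.1}$$

Let $Z_j=C^*(Q;\tau_{\le t-j}\mathcal Y)$, with differential $\partial$. The filtration $Z_0\supset Z_1\supset Z_2$ induces a filtration of $C^*(\Sigma;Z_0)$, which gives the hypercohomology spectral sequence of $Q\times\Sigma$.

By the hypothesis and naturality, there is a total cochain
$$z=z_0+z_1+\cdots,\qquad z_a\in C^a(\Sigma;Z_0^{t+1-a}),$$
which represents $\nu\eta$ modulo $Z_1$, and whose total coboundary takes values in $Z_2$ and represents $\pm\nu w$.

We have $H^{t+1}(Z_0/Z_1)=H^1(Q;Y_0)=0$. So after changing $z$ by a total coboundary, we may assume $z_0\in Z_1$. Let $b$ be its class in $H^{t+1}(Z_1/Z_2)=M_1$. Then $\delta b=[\partial z_0]=\pm\nu w$.

The next component of the total coboundary gives
$$\partial z_1(\sigma)\equiv\sigma z_0-z_0\pmod{Z_2}.$$
So $z_1(\sigma)$ defines a class $\xi(\sigma)\in H^t(Z_0/Z_1)=M_0$ with $\delta\xi(\sigma)=\sigma b-b$. The component after that shows that $\xi$ is a cocycle. It represents $\nu\eta$ by construction.

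*Step 2. The components of $b$ are constant along words of length at least 3.*

By Lemma 7.1, $M_0=\mathcal M([t],0)\otimes\operatorname{sgn}$. The $i$th component of $\delta:M_0\to M_1$ substitutes $\pm e$ for $X_i$. By the same lemma it is an isomorphism onto the $i$th summand of $M_1$.

Use these isomorphisms to write $b=(b_1,\dots,b_t)$ with $b_i\in M_0$. The first map $\delta$ becomes the diagonal. Since it is equivariant, the first equation of (7.1) reads
$$\xi(\sigma)=\sigma b_{\sigma^{-1}i}-b_i\qquad\text{for every }i. \tag{7.2}$$

Let $\kappa_{ij}$ substitute $e$ for both $X_i$ and $X_j$. Since $\delta^2=0$, the $\{i,j\}$-component of $\delta b$ is $\pm\kappa_{ij}(b_i-b_j)$. Each component of $\nu w$ is $2\alpha(w)$. So the second equation of (7.1) gives
$$\kappa_{ij}(b_i-b_j)\in\mathcal D. \tag{7.3}$$

Apply (7.2) to the transposition $\sigma=(ij)$, with the indices $i$ and $j$. It gives $\sigma(b_i-b_j)=-(b_i-b_j)$. Because of the sign twist in $M_0$, this says that $b_i-b_j$ is symmetric in the letters $X_i$ and $X_j$.

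Let $M^{ij}\subseteq M_0$ be the span of the monomials in which $X_i$ and $X_j$ lie in one word of length at least 3. By Lemma 7.1, $\kappa_{ij}$ induces an injection on the coinvariants of $M^{ij}$ for the exchange of these two letters. As $p$ is odd, it is injective on symmetric elements of $M^{ij}$.

Moreover $\kappa_{ij}(M^{ij})\cap\mathcal D=0$, and $\kappa_{ij}$ sends every other monomial into $\mathcal D$. Thus (7.3) implies
$$b_i\text{ and }b_j\text{ have the same component in }M^{ij}. \tag{7.4}$$

*Step 3. The cocycle $\xi$ is a coboundary.*

The module $M_0$ is a direct sum of lines spanned by monomials, and $\Sigma$ permutes these lines. Fix such a line $\ell$, with stabiliser $\Pi$. By Shapiro's lemma, it suffices to show that the $\ell$-component $\xi_\ell$ of $\xi|_\Pi$ is zero in $H^1(\Pi;\ell)$.

Let $\Pi^0$ be the normal subgroup preserving the set of letters of each word. It is a product of cyclic or dihedral groups. The quotient $\Pi/\Pi^0$ is a product of symmetric groups, permuting words of equal length and colour.

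A Sylow $p$-subgroup of $\Pi^0$ acts trivially on $\ell$. It only rotates words whose lengths are divisible by $p$. By (7.2) and (7.4), $\xi_\ell$ vanishes on it. So the class of $\xi_\ell$ vanishes on $\Pi^0$, and is inflated from $H^1(\Pi/\Pi^0;\ell^{\Pi^0})$. That group is zero by (4.3) and duality. ∎

### Invariant lifts

**Proposition 7.3.** *The map $H^j(\Gamma(p))^Q\to\widetilde H^j$ is surjective.*

*Proof.* Induct on $j$, and put $D=\tau_{<j}C$. Invariant lifts in degrees below $j$ give equivariant isomorphisms
$$H^*(N;\tau_{\le i}C)\cong\Lambda\otimes\widetilde H^{\le i}\qquad(i<j),$$
compatible as $i$ varies. By Proposition 5.1 there is an exact sequence
$$0\to H^j(N;D)\to H^j(N;C)\to\widetilde H^j\to0.$$
For $x\in\widetilde H^j$, let $\zeta\in H^1(Q;H^j(N;D))$ be its boundary. We must show that $\zeta=0$.

The cone of $\tau_{\le j}R\Gamma(N,D)\to\tau_{\le j}R\Gamma(N,C)$ is $\widetilde H^j[-j]$. So $\zeta$ lifts to $H^{j+1}(Q;\tau_{\le j}R\Gamma(N,D))$. It is therefore a permanent cycle in the Hochschild–Serre spectral sequence $E(D)$. This spectral sequence is a module over (4.1), and
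$$E_2(D)=H^*(Q;\Lambda)\otimes\widetilde H^{<j}.$$

Suppose $\zeta\ne0$. Let $i$ be the largest index for which $\zeta$ has a nonzero component in $H^1(Q;\Lambda^{j-i})\otimes\widetilde H^i$. Choose a functional $\lambda$ on $\widetilde H^i$, extended by zero in other degrees, such that $\eta=(1\otimes\lambda)\zeta\ne0$.

The class $\zeta$ lies in $E_2(\tau_{\le i}C)$, which injects into $E_2(D)$. So it is a $d_2$-cycle there. Let $w\in E_2^{4,j-2}(\tau_{\le i}C)$ represent its $d_3$. The functional $\lambda$ defines a map $\tau_{\le i}C\to k[-i]$, which induces $1\otimes\lambda$ on $E_2$. Hence $d_2\eta=0$, and $(1\otimes\lambda)w$ represents $\pm d_3\eta$.

In $E(D)$ we have $d_3\zeta=0$. So, for a homogeneous basis $(y_r)$ of $\widetilde H^{<j}$, there are classes $a_r\in H^2(Q;\Lambda)$ with
$$w=d_2\Big(\sum_ra_ry_r\Big)=\sum_r\big(d_2(a_r)\,y_r\pm a_r\,d_2(y_r)\big).$$
Each $d_2(y_r)$ lies in $H^2(Q;\Lambda)\otimes\widetilde H^{<j}$. Thus $(1\otimes\lambda)w$ is the sum of a $d_2$-boundary and a decomposable class. Proposition 7.2 gives $\eta=0$, a contradiction. ∎

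Together with §6, this proves Theorem A(4b) and completes the proof of Theorem A.

## 8. Regular primes and sharpness

**Proof of Corollary B(3).** By [Ca], as recalled in the introduction of [RW], we have $\widetilde H^*=H^*(\Omega^\infty F)$. Here $F$ is the fibre of the map between the 1-connected covers of the $p$-completed spectra $K(\mathbb Z)$ and $K(\mathbb Z_p)$.

After $p$-completion, $K(\mathbb Z_p)$ is the connective cover of $TC(\mathbb Z)$ [HM]. For odd regular $p$, the fibre of $K(\mathbb Z)\to TC(\mathbb Z)$ is $j\vee\Sigma^{-2}ko$, where $j$ is the connective image-of-$J$ spectrum [Ro, §3]. Since $K_2(\mathbb Z_p;\mathbb Z_p)=0$, we get $F\simeq\tau_{\ge2}j\vee\Sigma^2ko$.

So $\Omega^\infty F$ is $p$-adically equivalent to $BGL(\mathbb F_\ell)^+\times Sp/U$, where $\ell$ is a prime generating $(\mathbb Z/p^2)^\times$. The first factor has cohomology $\bigotimes_{i\ge1}\Lambda[y_{2i(p-1)-1}]\otimes k[z_{2i(p-1)}]$ by [Qu]. The second has cohomology $k[x_2,x_6,\dots]$. Now apply Corollary B(1). ∎

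**Proposition 8.1.** *For $p^m=3$ and $n$ large, formula $(*)$ fails additively in degree 2.*

The proof uses $K_3$, in the manner of Calegari's work in degree 2 [Ca].

*Proof.* Sections restrict to smaller $n$, so we may assume $3\nmid n$. Put $G=SL_n(\mathbb Z_3)$, $N=G(3)$ and $Q=SL_n(\mathbb F_3)$.

The stable continuous cohomology of $G$ is that of the simply connected cover of the 3-adic $K$-theory space of $\mathbb Z_3$ [Pa]. The first nonzero homotopy group of that space is
$$K_3(\mathbb Z_3;\mathbb Z_3)=H^1(\mathbb Q_3,\mathbb Z_3(2))\cong\mathbb Z_3\oplus\mathbb Z/3.$$
So $H^3(G)$ has dimension 2, and contains a nonzero class $u$ which lifts to $\mathbb Z/3^r$ for every $r$.

The class $u$ vanishes on $SL_n(\mathbb Z)$, whose integral $H_2$ is $\mathbb Z/2$ and whose integral $H_3$ is finite. Also $\widetilde H^1=0$, by the congruence subgroup property. So $u$ is the transgression of some $x\in\widetilde H^2$. It suffices to show that $u|_N\ne0$, since then $x$ does not lift to $SL_n(\mathbb Z,3)$.

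Consider the spectral sequence $H^a(Q;\Lambda^t)\Rightarrow H^{a+t}(G)$. By [Qu], Proposition 3.1 and Lemma 3.2,
$$E_2^{3,0}=E_2^{1,2}=0,\qquad\dim E_2^{2,1}\le1,\qquad\dim E_2^{0,3}\le1.$$
The last two terms must therefore be one-dimensional and survive. So the kernel of $H^3(G)\to H^3(N)$ is spanned by a class $u'$ detected in $E_2^{2,1}$, and no differential enters $E_2^{2,2}$.

The Bockstein $\beta$ acts on this spectral sequence. On $H^1(N)$ it is, up to sign, the dual $U\to\Lambda^2U$ of the Lie bracket. This map is equivariantly split injective, because the Killing form is nondegenerate. Hence $\beta u'$ is nonzero in $E_\infty^{2,2}$. Since $\beta u=0$, the class $u$ is not a multiple of $u'$. ∎

**Proposition 8.2.** *For $p\ge5$ and $\Gamma=SL_n(\mathbb Z[\zeta_p])$, the isomorphism of Theorem A(2) at level $p$ cannot be chosen equivariant.*

*Proof.* By [BMS], $\Gamma(p^j)/[\Gamma,\Gamma(p^j)]=SK_1(\mathbb Z[\zeta_p],p^j)$. For $j\ge1$, its $p$-part has order $p^r$ with $r=\min(1,\lfloor j-\frac1{p-1}\rfloor)$. Therefore
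$$H^1(\Gamma(p))^\Gamma=0,\qquad H^1(\Gamma(p^2))^\Gamma=k.$$
Since $U^\Gamma=0$, the second equality and Theorem A(4a) give $\widetilde H^1=k$. By the first equality, its generator has no invariant lift at level $p$. ∎
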